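# Kelly-width, DAG-width and the cost of monotonicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that digraphs of DAG-width at most 5 can have arbitrarily large Kelly-width. This refutes a conjecture of Hunter and Kreutzer. On the same digraphs four cops catch an invisible inert robber, so the monotonicity cost of that game is unbounded. For the visible robber, in contrast, we prove that the cost is bounded: if $k$ cops win, then $2^{O(k)}$ cops win monotonically. We also prove that recognising Kelly-width at most $k$ is NP-complete for every fixed $k\ge3$, and that Kelly-width is NP-hard to approximate within any constant factor.

## 1. Introduction

DAG-width [3] and Kelly-width [5], written $\mathrm{dagw}$ and $\mathrm{kw}$, generalise treewidth to digraphs. They are the numbers of cops needed to catch, *monotonically*, a visible robber and an invisible inert robber, respectively. Write $\mathrm{vis}$ and $\mathrm{inert}$ for the corresponding numbers without monotonicity.

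### Previous results

*Comparing the widths.* Hunter and Kreutzer [5, Conjecture 30] conjectured that the two widths are within constant factors of each other. Amiri, Kaiser, Kreutzer, Rabinovich and Siebertz [2, 6] proved $\mathrm{dagw}=O(\mathrm{kw}^2)$. It was open whether $\mathrm{kw}$ is bounded by any function of $\mathrm{dagw}$.

*Monotonicity.* Kreutzer and Ordyniak [8] gave examples with $\mathrm{kw}/\mathrm{inert}=7/6$, and examples with $\mathrm{dagw}/\mathrm{vis}$ tending to $4/3$. For both games it was open whether the monotone number is bounded by any function of the unrestricted one. Kaiser et al. [6] call these "arguably the most important open problems in cops and robber games". They obtain a quadratic bound for the restricted class of weakly monotone strategies against a visible robber.

*Complexity.* Kelly-width at most 2 is recognisable in polynomial time, by Meister, Telle and Vatshelle [9]. The recognition problem for fixed $k$, raised in [5], was open for $k\ge3$. Kintali, Kothari and Kumar [7] gave an $O(\log^{3/2}n)$-approximation. The hardness results known to me are inherited from treewidth, such as constant-factor inapproximability under the Small Set Expansion hypothesis [10]. They say nothing about fixed width, where treewidth is decidable in linear time [4].

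### New results

**Theorem 1.** For every fixed $k\ge3$, deciding whether $\mathrm{kw}(D)\le k$ is NP-complete.

**Theorem 2.** For every $K\ge2$ there is a digraph $D$ on $2^{O(K\log K)}$ vertices with $\mathrm{dagw}(D)\le5$, $\mathrm{inert}(D)\le4$ and $\mathrm{kw}(D)>K$.

**Theorem 3.** For every fixed $K\ge6$, it is NP-hard to distinguish $\mathrm{kw}(D)\le6$ from $\mathrm{kw}(D)>K$. For every $\varepsilon>0$, Kelly-width has no polynomial-time $(\log n)^{1-\varepsilon}$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.

**Theorem 4.** If $\mathrm{vis}(D)\le k$ or $\mathrm{inert}(D)\le k$, then $\mathrm{dagw}(D)\le67k\,3^k$.

Theorem 1 and [9] classify the recognition problem for every fixed $k$. Theorems 2 and 4 settle the boundedness question for both games, with opposite answers. I do not know whether the bound in Theorem 4 can be made polynomial.

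### Method

The proofs of Theorems 1–3 share features with the proof by Aboulker, Oijid, Petit, Rocton and Simon [1] that degreewidth 1 is NP-hard. Their *transfer digraph* is a bundle of parallel paths of length two. By the pigeonhole principle, an order with a small degree budget cannot break all these paths, so the bundle imposes a precedence constraint. In their reduction, breaking a clause cycle selects a literal, and selecting complementary literals creates a cycle that cannot be broken.

Theorem 1 has a similar design for elimination orders. The constructions for Theorems 2 and 3 contain nested transfer digraphs, where the middle vertices of each serve as exits for the next level. Theorem 4 uses a separate argument.

## 2. Definitions

Digraphs are finite and nonempty, and paths are directed. For $Q\subseteq V=V(D)$, let $\partial Q$ be the set of vertices outside $Q$ with an in-neighbour in $Q$. A *strong set* is a nonempty set inducing a strongly connected subgraph. Singletons are strong sets. A strong set that meets $Q$ and avoids $\partial Q$ is contained in $Q$.

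**Kelly-width.** Given a linear order $\prec$ of $V$, let $\mathrm{back}(v)$ be the set of $w\prec v$ reachable from $v$ by a path whose internal vertices all come after $v$. The *width* of the order is $\max_v|\mathrm{back}(v)|$. By [5], $\mathrm{kw}(D)$ is one plus the minimum width. (Our orders are the reverses of their elimination orders.) Two facts are immediate.

* **(F1)** If $d$ paths from $v$ end before $v$ in the order, and no vertex before $v$ lies on two of them, then $|\mathrm{back}(v)|\ge d$.
* **(F2)** If $v$ is the first vertex of a strong set $C$, then $\mathrm{back}(v)$ contains every vertex of $\partial C$ that precedes $v$.

**The games.** The cops occupy successive sets $X_0=\emptyset,X_1,X_2,\dots$ of size at most $k$.

In the *visible* game, the robber chooses a starting vertex. When $X_{i+1}$ is announced, he may run along a path in $D-(X_i\cap X_{i+1})$. He is caught if he ends in $X_{i+1}$. By [3], $\mathrm{dagw}(D)$ is the least number of cops who can win without the set of vertices reachable by the robber ever growing.

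In the *inert* game, the contaminated sets are $S_0=V$ and
$$S_{i+1}=(S_i\cup A_i)\setminus X_{i+1},$$
where $A_i$ is the set reachable from $S_i\cap X_{i+1}$ in $D-(X_i\cap X_{i+1})$. Vertices outside $S_i$ are *clean*. The cops win if some $S_i$ is empty.

**The region game.** We bound DAG-width using the following game with $w$ cops. A position is a set $Q$, the *region*, initially $V$. In each round:

1. the cops occupy a set $X\supseteq\partial Q$ with $|X|\le w$;
2. the robber names a vertex $r\in Q\setminus X$;
3. the cops choose a new region $Q'$ with $r\in Q'\subseteq Q\setminus X$ and $\partial Q'\subseteq X$.

The choice $Q'=Q\setminus X$ is always legal. If this set is empty, the new region is $\emptyset$.

If the cops can force the region $\emptyset$, then $\mathrm{dagw}(D)\le w$. Indeed, $Q'$ contains no cop and $\partial Q'$ stays occupied during the next move. So lifting the other cops makes no new vertex reachable for a visible robber in $Q'$.

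## 3. Proof of Theorem 1

An order is a certificate, so the problem is in NP. We first treat $k=3$, that is, orders of width at most 2.

Take a 3-SAT formula, and index the three literal occurrences of each clause by $\mathbb Z_3$. Create two vertices $a,b$. For each clause create a gadget $H$ on vertices $p_i,x_i,o_i,y_i,z_i$ ($i\in\mathbb Z_3$), with these out-neighbours:
$$p_i\to x_i;\quad x_i\to o_i,y_i;\quad o_i\to x_i,y_i,z_i;\quad y_i\to p_{i+1},a;\quad z_i\to p_{i+1},b.$$

For each pair of complementary occurrences, add a new digon $u\leftrightarrow u'$. Attach $u$ to one occurrence and $u'$ to the other, by adding arcs to the vertices $p$ and $x$ of that occurrence.

The digraph $D$ consists of five copies of this construction sharing only $a,b$, together with arcs from $a$ and $b$ to every vertex outside $\{a,b\}$.

**An order of width at most 2 gives a satisfying assignment.** Each of $a,b$ has at most two earlier out-neighbours. So some copy lies entirely after both, and we work in that copy. Call an occurrence *selected* if its $p$ precedes its $x$.

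Let $t$ be the first vertex of a clause gadget $H$.

* If $t=x_i$, then the paths $o_ix_i$, $o_iy_ia$ and $o_iz_ib$ give width at least 3, by (F1).
* If $t\in\{y_i,z_i\}$, put $C=H\setminus\{t\}$. If $t=o_i$, put $C=H\setminus\{o_i,z_i\}$. In each case $C$ is strong and $t,a,b\in\partial C$. So the width is at least 3, by (F2).

Thus $t=p_i$ for some $i$, and every clause has a selected occurrence.

Suppose two complementary occurrences are selected. Let $u$ be the later vertex of their digon, $u'$ the other vertex, and $p,x,o,y,z$ the vertices of the occurrence attached to $u$. If $x\prec u$, then $u',p,x\in\mathrm{back}(u)$. Otherwise, (F1) applies to $uu'$, $uxya$ and $uxozb$. Both cases contradict the width bound. So all selected literals can be made true.

**A satisfying assignment gives an order of width at most 2.** Choose one true occurrence in each clause. In each digon, call one vertex attached to an unchosen occurrence *late*, and the other *early*. Start the order with $a,b$. Then list the copies one after another, each as follows.

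1. List the early digon vertices. Their back-sets are $\{a,b\}$.
2. For each clause, with chosen index $i$, list $p_i$, whose back-set is $\{a,b\}$. Then list $y_j,z_j,o_j,x_j$ for $j=i-1,\ i-2,\ i$ in turn. Put $t_j=p_i$ if $j=i-1$, and $t_j=x_{j+1}$ otherwise. The four back-sets are $\{t_j,a\}$, $\{t_j,b\}$, $\{y_j,z_j\}$ and $\{o_j,y_j\}$.
3. List the late digon vertices. The back-set of each consists of its partner and the vertex $x$ of its occurrence.
4. List the remaining vertices $p_j$, with back-sets $\{x_j\}$.

**Larger $k$.** Adding a vertex $s$ joined to all others by digons increases Kelly-width by exactly one. For the upper bound, put $s$ first. Conversely, take an order of width $w$ and delete $s$. At most $w$ vertices preceded $s$, so their back-sets have size at most $w-1$. Every later vertex loses $s$ from its back-set. ∎

## 4. Nested transfer digraphs

A *test* in a digraph $G$ is a pair $(f,W)$ with $f\in V(G)$ and $W\subseteq V(G)$. For $S\subseteq V(G)$, let $\mathrm{view}(W,S)$ consist of the vertices of $S$ reachable from $W$ by a path with no other vertex in $S$. In particular, it contains $W\cap S$.

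An order of $G$ *$K$-passes* the test if some initial segment $S$ containing $f$ satisfies $|\mathrm{view}(W,S)|\le K$. In that case at most $K$ vertices of $W$ precede $f$.

Let $\mathcal T$ be a nonempty set of tests. We build a digraph $D(G,\mathcal T,h)$ along a rooted tree whose leaves have depth $h$.

* Each node $u$ has a vertex $r_u$. Each non-leaf also has its own copy $G_u$ of $G$.
* Each node $u$ has a *watch set* $W_u$, and each non-root has an *exit* $e_u$. The root's watch set is empty.
* For each test $(f,W)$ in the copy $G_u$, the node $u$ has two children, both with exit $f$. The *keep* child has watch set $W_u$. The *renew* child has watch set $W$.

Besides the arcs inside the copies of $G$, there are arcs

* from every vertex of $G_u$ to $r_u$ and $e_u$;
* from $r_u$ to $e_u$, to every vertex of $W_u$, and to $r_v$ for every proper descendant $v$ of $u$.

Undefined objects, such as the root's exit, are omitted throughout. Let $V_u$ consist of the vertices $r_v$ and the copies $G_v$ over all nodes $v$ in the subtree of $u$. Then
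$$\partial V_u\subseteq W_u\cup\{e_u\}.\tag{1}$$
If $W_u$ is nonempty, it lies in $G_p$ for a proper ancestor $p=p(u)$. The paths from $r_u$ through $W_u$ to $r_p$ form a transfer digraph.

**Lemma 5.** If no order of $G$ $K$-passes all tests, then every order of $D(G,\mathcal T,K+1)$ has width greater than $K$.

*Proof.* Suppose $\prec$ has width at most $K$. Call $r_v$ a *watcher* of the set $W_v$.

For each non-leaf $u$, choose a test $(f,W)$ that the induced order of $G_u$ does not $K$-pass. Every watcher $r$ of $W$ precedes $f$. Otherwise, $S=\{x\in V(G_u):x\prec r\}$ would contain $f$, and $\mathrm{view}(W,S)\subseteq\mathrm{back}(r)$ would show that the test is passed.

We construct a root-to-leaf path $u_0,\dots,u_{K+1}$. Write $r_i,e_i,W_i$ for the objects of $u_i$. We maintain the invariant
$$\text{every watcher of }W_i\text{ precedes all of }e_1,\dots,e_i.\tag{2}$$
It is vacuous for $i=0$. Given $u_i$, let $(f,W)$ be its chosen test.

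* If $f$ precedes all of $e_1,\dots,e_i$, take the renew child of this test. All watchers of $W$ precede $f=e_{i+1}$, so (2) persists.
* Otherwise take the keep child. All watchers of $W_i$ precede some $e_l\prec f$, so (2) again persists.

Let $r_i$ be the last of $r_0,\dots,r_{K+1}$ in $\prec$. It has an arc to $r_l$ for every $l>i$. For $l<i$, it has the path $r_i,e_i,e_{i-1},\dots,e_{l+1},r_l$, whose internal vertices come after $r_i$ by (2). Hence $|\mathrm{back}(r_i)|\ge K+1$, a contradiction. ∎

### Proof of Theorem 2

Let $G$ consist of $K+2$ isolated vertices, with the tests $(f,V(G)\setminus\{f\})$ for all $f$. No order $K$-passes the test of its last vertex. So $D=D(G,\mathcal T,K+1)$ has Kelly-width greater than $K$. It has $2^{O(K\log K)}$ vertices.

Put $Q_u=V_u\cup W_u$ and $X_u=\partial Q_u\cup\{r_u\}$. Our choice of tests ensures $e_u\notin W_u$. So $e_u,r_{p(u)},e_{p(u)}$ lie outside $Q_u$, and the construction gives the following.

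* **(a)** $\partial Q_u\subseteq\{e_u,r_{p(u)},e_{p(u)}\}$, so $|X_u|\le4$.
* **(b)** Every vertex of $G_u$ or $W_u$ has at most two out-neighbours, all in $X_u$.
* **(c)** For each child $v$ of $u$, the set $Q_v\cup\{e_v\}$ lies in $Q_u\setminus X_u$ and has its boundary in $X_u$.

*Five cops win the region game.* The initial region is $Q_{\mathrm{root}}$. In region $Q_u$, occupy $X_u$. If the robber names a vertex of $G_u$ or $W_u$, take that singleton as the region, by (b), and catch him in the next round. Otherwise he names a vertex of $V_v$ for a child $v$. Take the region $Q_v\cup\{e_v\}$, by (c), and then occupy $X_u\cup\{e_v\}$. This leaves the region $Q_v$, one level down the tree.

*Four cops win the inert game.* To *clear $x$ behind* a clean set $X$, move to $X$ and then to $X\cup\{x\}$. This cleans $x$ and can contaminate only vertices reachable from $x$ in $D-X$.

We claim that, if $\partial Q_u$ is clean, four cops can clean $V_u$ without contaminating any vertex outside $Q_u$. Use induction from the leaves. First clear $r_u$ behind $\partial Q_u$, so that $X_u$ is clean. For each child $v$ in turn, clear $e_v$ behind its out-neighbours and apply induction to $v$. This is allowed because $\partial Q_v\subseteq X_u\cup\{e_v\}$. It preserves earlier work because $Q_v$ avoids $X_u$ and the sets $V_{v'}$ of the other children. Finally, clear each vertex of $G_u$ behind its out-neighbours. The claim at the root completes the proof. ∎

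## 5. Proof of Theorem 3

**Lemma 6.** Suppose an order of $G$ 2-passes all tests, and each vertex of $G$ has at most two out-neighbours, all earlier in this order. Then $\mathrm{kw}(D(G,\mathcal T,h))\le6$ for every $h$.

*Proof.* Fix a witnessing initial segment for each test. Order $V_u$ recursively. Put $r_u$ first, followed by $G_u$ in the given order. Insert the block $V_v$ of each child $v$ directly after the witnessing segment of its test, breaking ties between blocks arbitrarily. Then $e_u$ precedes $V_u$ for every non-root $u$.

A vertex of $G_u$ has at most four out-neighbours, all earlier.

Now consider $r_u$, the first vertex of $V_u$. If $W_u$ is empty, then $\mathrm{back}(r_u)\subseteq\{e_u\}$ by (1). Otherwise, let $p=p(u)$. The vertices of $G_p$ preceding $r_u$ form the witnessing segment $S$ of the test that introduced $W_u$. Arcs leaving $G_p$ go to $r_p$ or $e_p$, both of which precede $r_u$. By (1),
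$$\mathrm{back}(r_u)\subseteq\{e_u,r_p,e_p\}\cup\mathrm{view}(W_u,S).$$
So the width is at most 5. ∎

Take a 3-SAT formula with clauses $1,\dots,m$ and occurrences $(c,i)$, where $i\in\mathbb Z_3$. We may assume that complementary occurrences exist and never lie in the same clause. Choose $N=2^q$ with $K<N\le2K$.

For each occurrence, $G$ has a class $L_{c,i}$ of $N$ vertices with no outgoing arcs. Given an order, let $\tau(L)$ be the last vertex of a class $L$. Call $(c,i)$ *selected* if $\tau(L_{c,i})\prec\tau(L_{c,i+1})$. In every order, every clause has a selected occurrence.

For each complementary pair $(c,i),(c',i')$ with $c<c'$, write
$$A=L_{c,i},\quad B=L_{c,i+1},\quad A'=L_{c',i'},\quad B'=L_{c',i'+1},$$
and add the following gadget. Let $\lambda$ be the empty word. Name the vertices of $A$ as $g(\beta,\lambda)$, for $\beta\in\{0,1\}^q$. For $1\le l\le q$, *level $l$* consists of new vertices $g(\beta,\sigma)$ with $\beta\in\{0,1\}^{q-l}$ and $\sigma\in[N^2]^l$. Their arcs are
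$$g(\beta,\sigma s)\to g(\beta0,\sigma),\ g(\beta1,\sigma)\qquad(s\in[N^2]).$$
For $|\beta|+|\sigma|=q-1$, put $P(\beta,\sigma)=\{g(\beta,\sigma s):s\in[N^2]\}$. Add all tests of these forms:

* **(T1)** $(f,P(\beta,\lambda))$, where $f\in B'$;
* **(T2)** $(g(\beta0,\sigma),P(\beta,\sigma))$, where $\sigma\ne\lambda$;
* **(T3)** $(f,A'\cup\{g(\lambda,\sigma)\})$, where $f\in B$ and $|\sigma|=q$.

**If an order $K$-passes all tests, the formula is satisfiable.** It suffices to show that no complementary pair is selected. Suppose one is, and consider its gadget.

We choose $\sigma\in[N^2]^q$ letter by letter, so that every $g(\beta,\sigma')$ with $\sigma'$ a nonempty prefix of $\sigma$ comes after $\tau(B')$. Given the current prefix $\sigma'$, each set $P(\beta,\sigma')$ has at most $K$ vertices before $\tau(B')$. This follows from (T1) if $\sigma'=\lambda$, and otherwise from (T2) and the previous choice. There are at most $N$ such sets and $NK<N^2$, so some next letter works for all of them.

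Let $S$ witness (T3) for this $\sigma$ and $f=\tau(B)$. Since $\tau(A)\prec\tau(B)$, we have $A\subseteq S$. Since $|A'|>K$, we have $\tau(A')\notin S$, and hence $\tau(B')\notin S$. All the vertices chosen above are therefore outside $S$. They provide paths from $g(\lambda,\sigma)$ to every vertex of $A$. The view thus has size at least $N>K$, a contradiction.

**If the formula is satisfiable, Lemma 6 applies.** Choose a true occurrence $(c,i)$ in each clause. List the clauses in increasing order, and the classes of clause $c$ in the order $L_{c,i},L_{c,i+2},L_{c,i+1}$. Exactly the chosen occurrences are selected. Insert the new vertices of each gadget, level by level, after its class $B'$ and before the next class. All arcs now point to earlier vertices.

For (T1), end $S$ at $\tau(B')$. For (T2), end $S$ with level $|\sigma|$. In both cases the view is $\{g(\beta0,\sigma),g(\beta1,\sigma)\}$, with $\sigma=\lambda$ for (T1).

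For (T3), at least one of the two occurrences is unselected. If $(c,i)$ is unselected, then $B$ precedes $A$. Ending $S$ at $\tau(B)$ gives an empty view. Otherwise $B'$ precedes $A'$. Ending $S$ with level $q$ gives the view $\{g(\lambda,\sigma)\}$.

**The gap.** By Lemmas 5 and 6, $D(G,\mathcal T,K+1)$ has Kelly-width at most 6 if the formula is satisfiable, and greater than $K$ otherwise. Both $|V(G)|$ and $|\mathcal T|$ are at most $m^22^{O(\log^2K)}$. So the number $n$ of vertices and the construction time are at most
$$2^{O(K(\log m+\log^2K))}.$$
This is polynomial for fixed $K$.

For the second assertion, take $K=\lceil(\log m)^d\rceil$, where the constant $d$ satisfies $(1+1/d)(1-\varepsilon)<1$. The reduction takes quasipolynomial time, and $\log n=O(K^{1+1/d})$. Hence $6(\log n)^{1-\varepsilon}=o(K)$, and the approximation would decide satisfiability. ∎

## 6. Proof of Theorem 4

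Fix $k\ge1$. A *trap family* in $D$ is a family $\mathcal R$ of vertex sets with $\emptyset\in\mathcal R$ and $|\partial R|\le k$ for all $R\in\mathcal R$. The cops *solve* $(D,\mathcal R)$ if, in the region game, they can force a region contained in a member of $\mathcal R$. For $C\subseteq V$, the family $\mathcal R|C=\{R\cap C:R\in\mathcal R\}$ is a trap family in $D[C]$.

### 6.1 Combining strategies along a chain

A *$b$-chain* is a sequence $\emptyset=W_0\subset\dots\subset W_m=V$ with all $|\partial W_i|\le b$. Its *pieces* are the sets $W_i\setminus W_{i-1}$.

**Lemma 7.** If $w$ cops solve $(D[C],\mathcal R|C)$ for every piece $C$ of a $b$-chain, then $w+6b+2k$ cops solve $(D,\mathcal R)$.

*Proof.* Call $(Q,R,t)$, with $R\in\mathcal R$, a *state* if
$$Q\subseteq R\cup W_t,\qquad Q\cap\partial W_t=\emptyset,\qquad W_t\setminus Q\subseteq\partial(R\cup W_{t-1}),\qquad|\partial Q|\le w+3b+k.$$
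The third condition is void for $t=0$. Initially $(V,\emptyset,m)$ is a state, and a state with $t=0$ is won. From the region $Q$ of a state with $t>0$, the cops will either win or reach a state with smaller index. Put $S_l=R\cup W_l$, so that $\partial S_l\subseteq\partial R\cup\partial W_l$.

*Step 1.* For $l=t,t-1,\dots,1$, with current region $Q\cap S_l$, occupy
$$X=\partial Q\cup\partial W_t\cup\partial S_l\cup\partial S_{l-1}.$$
This takes at most $w+6b+2k$ cops. If the robber names a vertex of $S_{l-1}$, continue with the region $Q\cap S_{l-1}$, which avoids $X$ and has its boundary in $X$. If this happens for every $l$, the final region lies in $R$.

Otherwise, for some $l$, he names a vertex of $W_l\setminus S_{l-1}$. Take the region
$$Q'=(W_t\cap S_l)\setminus\partial S_{l-1}.$$
This set avoids $\partial S_{t-1}$: by definition if $l=t$, and because $S_l\subseteq S_{t-1}$ otherwise. The third state condition therefore gives $Q'\subseteq Q$. It follows that $Q'\subseteq(Q\cap S_l)\setminus X$. Also $\partial Q'\subseteq\partial W_t\cup\partial S_l\cup\partial S_{l-1}\subseteq X$, so the choice is legal.

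*Step 2.* Occupy $\partial Q'\cup\partial W_l$, which has size at most $3b+k$. If the robber names a vertex outside $W_l$, then $l<t$, and $(Q'\setminus\partial W_l,R,l)$ is a state. Otherwise take the region $Q'\cap W_l=W_l\setminus\partial S_{l-1}$.

*Step 3.* Occupy $B=\partial W_l\cup\partial W_{l-1}\cup\partial S_{l-1}$. This set has size at most $2b+k$ and avoids $W_{l-1}$. With $C=W_l\setminus W_{l-1}$, the remaining region is $(C\setminus B)\cup W_{l-1}$.

Keep $B$ occupied and simulate the $w$-cop strategy on $D[C]$. When its region is $P$, use the region $(P\setminus B)\cup W_{l-1}$, whose boundary lies in $B\cup\partial_{D[C]}P$.

If the robber ever names a vertex of $W_{l-1}$, pass to the state $(W_{l-1},R,l-1)$. Otherwise the simulation ends with $P\subseteq R'$ for some $R'\in\mathcal R$, and $|\partial_{D[C]}P|\le w$. Then $((P\setminus B)\cup W_{l-1},R',l-1)$ is a state. ∎

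### 6.2 Schemes

A strong set is *live* if it is contained in no member of $\mathcal R$. For $0\le j\le k$, a *$j$-scheme* for $(D,\mathcal R)$ is a finite sequence of pairs $(A_i,Y_i)$ of vertex sets such that:

* $|\partial A_i|\le j$ and $|Y_i|\le k$ for all $i$;
* every live set $C$ is contained in some $A_i$, and meets $Y_{\rho(C)}$, where $\rho(C)$ is the least such index.

**Lemma 8.** If $\mathrm{vis}(D)\le k$ or $\mathrm{inert}(D)\le k$, then $(D,\{\emptyset\})$ has a $k$-scheme.

*Proof.* In the visible game, list the positions $(X,r)$ with $r\notin X$ from which $k$ cops win, in nondecreasing order of the number of rounds needed. For each, let $A$ be the set reachable from $r$ in $D-X$, and let $Y$ be an optimal next move. A strong set $C$ lies in the set $A$ of $(\emptyset,r)$ for any $r\in C$. If $C\subseteq A\setminus Y$ for some position, the robber can answer $Y$ by moving to a vertex $r'\in C$. Then $(Y,r')$ is earlier in the list and its set contains $C$, as required.

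In the inert game, take a winning play, with the notation of Section 2. List the pairs $(A_i,X_{i+1})$ in decreasing order of $i$. For a strong set $C$, let $t$ be the last time with $C\subseteq S_t$. Then $C$ avoids $X_t$ and meets $X_{t+1}$, so $C\subseteq A_t$. Let $i\ge t$ be largest with $C\subseteq A_i$. If $C$ avoided $X_{i+1}$, then $C\subseteq S_{i+1}$, contradicting the choice of $t$. ∎

The next lemma is the standard packing–covering argument for directed treewidth, phrased for schemes.

**Lemma 9.** Suppose $(D,\mathcal R)$ has a $j$-scheme. Every family of live sets without $\nu+1$ pairwise disjoint members has a hitting set of size at most $2k\nu$.

*Proof.* The empty family is trivial. Otherwise choose a member $C$ minimising $i=\rho(C)$. A member that meets $C$ and avoids $\partial A_i$ lies in $A_i$. Its value of $\rho$ is then $i$, so it meets $Y_i$. Thus the members avoiding $\partial A_i\cup Y_i$ are all disjoint from $C$. Apply induction to them with $\nu-1$. ∎

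Given a scheme and $Z\subseteq V$, call $A_i$ *big* if $|A_i\cap Z|>|Z|/2$. Any two big sets intersect. Let $\mathcal R_Z$ be the trap family consisting of $\mathcal R$ and all $A_i$ that are not big.

**Lemma 10.** Let $D$ be strongly connected, let $(D,\mathcal R)$ have a $j$-scheme with $j\ge1$, and let $Z\subseteq V$. Then $D$ has a $6k$-chain in which every piece $C$ is strong and $(D[C],\mathcal R_Z|C)$ has a $(j-1)$-scheme.

*Proof.* Call a strong set $C$ *hard* if it lies in no member of $\mathcal R_Z$ and some big $A_i$ with $i<\rho(C)$ has $\partial A_i\subseteq C$. Fix such a set and call it $A(C)$.

*Singletons and strong sets that are not hard are acceptable pieces.* For a singleton $C$, use the one-term scheme $(C,C)$. If $C$ lies in a member of $\mathcal R_Z$, use the empty scheme. Otherwise, use the pairs $(A_i\cap C,Y_i\cap C)$ for the big sets $A_i$ with $i\le\rho(C)$. For $i<\rho(C)$, some vertex of $\partial A_i$ lies outside $C$, so the boundary in $D[C]$ has size at most $j-1$. For $i=\rho(C)$, that boundary is empty. Finally, if a strong set $B\subseteq C$ lies in no member of $\mathcal R_Z$, then $\rho(B)\le\rho(C)$ and $A_{\rho(B)}$ is big. So the pair needed for $B$ is retained.

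*Disjoint hard sets are linearly ordered.* Let $C,C'$ be disjoint and hard, with $\rho(C)\le\rho(C')$. We claim that
$$C'\cap A(C)=\emptyset\qquad\text{and}\qquad C\subseteq A(C').\tag{3}$$
The index of $A(C)$ is less than $\rho(C')$, so $C'\not\subseteq A(C)$. Since $C'$ avoids $\partial A(C)\subseteq C$, the first assertion follows.

Take a shortest path to $C$ from a vertex of $A(C)\cap A(C')$. All its vertices except possibly the last lie in $A(C)$. So it avoids $C'\supseteq\partial A(C')$, and therefore stays in $A(C')$. Thus $C$ meets $A(C')$ and avoids its boundary. This proves (3).

*The chain.* Take a largest family $C_1,\dots,C_m$ of pairwise disjoint hard sets, in nondecreasing order of $\rho$. Put
$$U_0=\emptyset,\qquad U_s=A(C_1)\cup\dots\cup A(C_s)\quad(1\le s\le m),\qquad U_{m+1}=V.$$
By (3), $U_s$ contains $C_l$ for $l<s$ and avoids $C_l$ for $l>s$. In particular, $\partial U_s\subseteq\partial A(C_s)$ for $1\le s\le m$. So $|\partial U_s|\le k$ for all $s$.

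The layer $L_s=U_{s+1}\setminus U_s$ meets no chosen set other than $C_s$ and $C_{s+1}$. By maximality of $m$, it does not contain three pairwise disjoint hard sets. Lemma 9 gives at most $4k$ vertices of $L_s$ hitting all hard sets contained in $L_s$. Add $\partial U_s\cap L_s$ to obtain a set $T_s\subseteq L_s$ of size at most $5k$.

Grow $U_s$ to $U_{s+1}$ by adding the strong components of $D[L_s\setminus T_s]$ in reverse topological order, and then the vertices of $T_s$ one at a time. Each intermediate set has its boundary in $T_s\cup\partial U_{s+1}$, of size at most $6k$. Each piece is a singleton or a strong set that is not hard. ∎

### 6.3 The induction

We induct on $j$. The idea of saving a cop by restricting a strategy to a strong subgraph also appears in the treatment of weak monotonicity in [6].

**Lemma 11.** If $D$ is strongly connected and $(D,\mathcal R)$ has a $j$-scheme, then $F(j)=67k\,3^j-58k$ cops solve $(D,\mathcal R)$.

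*Proof.* Let $j=0$. Every nonempty $A_i$ equals $V$, so a single set $Y$ of size at most $k$ hits all live sets. The strong components of $D-Y$ in reverse topological order, followed by the vertices of $Y$, give a $k$-chain. Each piece is a singleton or lies in a member of $\mathcal R$, so one cop solves it. By Lemma 7, $1+8k\le F(0)$ cops suffice.

Now let $j\ge1$, and put $g=F(j-1)+38k$. By Lemma 10, induction and Lemma 7, $g$ cops solve $(D,\mathcal R_Z)$ for every $Z$.

The cops play in phases. Each phase starts with a region $Q$ whose boundary $Z$ has size at most $2g+2$. Initially $Q=V$. The cops keep $Z$ occupied and simulate, from its beginning, the $g$-cop strategy for $(D,\mathcal R_Z)$. When the simulated region is $P$, the actual region is $Q\cap P$. This is legal because $Z\cap Q=\emptyset$ and
$$\partial(Q\cap P)\subseteq\partial P\cup(Z\cap P).$$

The simulation ends with $|\partial P|\le g$ and with $P$ contained in a member of $\mathcal R_Z$. If that member belongs to $\mathcal R$, or if the actual region ever becomes empty, the cops have won. Otherwise $|Z\cap P|\le|Z|/2$, so $|\partial(Q\cap P)|\le2g+1$. The cops occupy this boundary and one vertex of $Q\cap P$. The remaining region is strictly smaller than $Q$ and has boundary of size at most $2g+2$. The next phase starts there.

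The process terminates, and it uses at most $3g+2\le3F(j-1)+116k=F(j)$ cops. ∎

To prove Theorem 4, take the $k$-scheme from Lemma 8. Intersecting its sets with a strong component $C$ of $D$ gives a $k$-scheme for $(D[C],\{\emptyset\})$. By Lemma 11, $F(k)$ cops solve each component. The strong components, in reverse topological order, are the pieces of a $0$-chain. By Lemma 7, $F(k)+2k\le67k\,3^k$ cops force the empty region in $D$. ∎
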